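\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Two-Sided Small Ball and Persistence Bounds\\ for Arbitrarily Correlated Gaussian Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the probability that a Gaussian process stays in a narrow band, or on one side of a barrier. Matching bounds for these probabilities have so far required regularity of the covariance or of a metric entropy. We give bounds that hold for every covariance and in every dimension. They are stated through the expected degrees of freedom of a metric projection, integrated over dilations of the target set. This integral determines the small ball function up to a factor 2 in the radius and in the value. It is asymptotically exact when that function is slowly varying. We deduce a geometric characterization: up to universal constants, the small ball function is an explicit integral of the inverse modulus of continuity of the process on its absolutely convex hull. For one-sided events, a convex variational problem gives the logarithm of every Gaussian orthant probability within a factor 4.
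\end{abstract}

\section{Introduction}

Small ball and persistence probabilities have been studied for decades. They govern Chung-type limit laws, the contraction of Gaussian process posteriors and the entropic repulsion of random surfaces. They are also the acceptance probabilities of maximum-type tests for correlated data. For a centered Gaussian process $(X_i)_{i\in I}$ on a countable set, the quantities of interest are
\begin{equation}\label{eq.psi}
\psi(s)=-\log\PP\Big(\sup_i|X_i|\le s\Big)
\qquad\text{and}\qquad
-\log\PP(X_i\ge0\text{ for all }i).
\end{equation}
See \citet{LiShao01} and \citet{AS15} for surveys.

The upper tail of the supremum has a complete theory. Concentration reduces it to $\E\sup_iX_i$, and the majorizing measure theorem of \citet{Tal87} determines that expectation up to universal constants for every process. To our knowledge, the quantities in (\ref{eq.psi}) have had no such theory. Three things are missing. First, one wants upper and lower bounds of the same form, valid without assumptions on the correlations. Secondly, the answer should be expressible through the geometry of the process. Thirdly, the method should reach one-sided events, where symmetry is lost.

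The known results address these points in particular regimes. \citet{KL93} linked $\psi$ to the metric entropy of the Cameron--Martin ball. Their inequalities contain $\psi$ on both sides and are inverted under regularity assumptions. \citet{LL99} completed the inversion for polynomial rates, and \citet{AILZ09} treated slowly varying rates. Entropy alone cannot settle the general case, since it does not even decide whether a process is bounded. The estimates of \citet{Tal93}, \citet{LO05} and \citet{PV18} are one-sided and can be far from sharp for a given process. For persistence, matching orders are known under conditions on the correlations or on the spectrum \citep{BDZ95,LiShao04,DM17,FFN21}.

Closest to our approach is \citet{Cou26}. He studies the Gaussian codimension $\E\,d(Z,K)^2$ of a convex set $K$, where $Z$ is standard Gaussian and $d$ is Euclidean distance. He shows that it is at most $-2\log\PP(Z\in K)$, and he observes that there is no converse. The same random distance appears in work on enlarged and randomly centered balls \citep{Tal93,DL05}, where it is again controlled by $\psi$.

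The idea of this paper is that a converse does hold once all dilations of $K$ are used together. For a finite vector the result has a statistical reading. Let $N(t)$ be the expected degrees of freedom of the lasso with penalty $t$, fitted to pure noise, when the Gram matrix of the design is the covariance of $X$. Then
\begin{equation}\label{eq.intro}
\frac12\,\psi(2s)\ \le\ \int_s^\infty N(t)\,\frac{dt}{t}\ \le\ \psi(s)\qquad\text{for all }s>0.
\end{equation}
The left inequality comes from an explicit transport map, namely a Pareto average of the projections onto the dilations. The right inequality comes from representing the conditioned Gaussian as a martingale and clipping its volatility at every level.

Section \ref{S.model} sets up the functionals. Section \ref{S.ball} gives the small ball bounds and examines their sharpness. Section \ref{S.geom} converts them into a geometric characterization. Section \ref{S.pers} treats general convex sets and persistence. Section \ref{S.disc} discusses what the results leave open. All proofs are in the Appendix.

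\section{Models and Functionals}\label{S.model}

Let $Z$ be a standard Gaussian vector in $\R^n$ with law $\gamma$. Let $K\subset\R^n$ be nonempty, closed and convex. Write $\Pi_K$ for the Euclidean projection onto $K$, and put
\[
\Psi(K)=-\log\gamma(K),\qquad
D_K(t)=\E\,d(Z,tK)^2,\qquad
N_K(t)=\E\tr\big(I-\nabla\Pi_{tK}(Z)\big).
\]
The map $\Pi_K$ is the gradient of the convex function $(|z|^2-d(z,K)^2)/2$, and it is 1-Lipschitz. Hence its Jacobian exists almost everywhere, is symmetric, and lies between $0$ and $I$. The number $N_K(t)$ is the degrees of freedom of the residual $Z-\Pi_{tK}Z$, in the sense of \citet{MW00}. Our main functional is
\begin{equation}\label{eq.A}
A(K)=\frac12D_K(1)+\int_1^\infty D_K(t)\,\frac{dt}{t}\ \in[0,\infty].
\end{equation}

\begin{lemma}\label{L.df}
If $A(K)<\infty$, then $0$ is an interior point of $K$. If $0\in K$, then $D_K$ is nonincreasing,
\[
N_K(t)=D_K(t)-\frac t2D_K'(t)\ge D_K(t),
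\qquad\text{and}\qquad
A(K)=\int_1^\infty N_K(t)\,\frac{dt}{t}.
\]
\end{lemma}

A finite Gaussian vector can be written as $X_i=\ip{v_i}{Z}$. Its small ball function is then $\psi(s)=\Psi(sK)$, where
\begin{equation}\label{eq.K}
K=\{z:\ |\ip{v_i}{z}|\le1\text{ for all }i\}.
\end{equation}
We write $\mathcal A(s)=A(sK)=\int_s^\infty N_K(t)\,dt/t$. Adding coordinates to $X$ shrinks $K$, so it increases $\psi$, $D_K$ and $\mathcal A$. For a countable process we define $\mathcal A$ as the increasing limit over finite subvectors. No constant below depends on the dimension, so the bounds pass to this limit. In particular they cover every Gaussian measure on a separable Banach space.

\section{Small Ball Probabilities}\label{S.ball}

We first identify $N_K$ in familiar cases, and then state the bounds.

\subsection{Examples of the Degrees of Freedom}

If $K$ is a polyhedron, then $N_K(t)$ is the expected codimension of the smallest face of $tK$ that contains $\Pi_{tK}Z$. For the set (\ref{eq.K}), the vector $Z-\Pi_{tK}Z$ is the lasso fit of $Z$ on the predictors $v_i$ with penalty $t$. Thus $N_K(t)$ is the expected rank of the selected predictors \citep{TT12}. For independent $X_i$ with variances $\sigma_i^2$ it equals $\sum_i2\bar\Phi(t/\sigma_i)$, where $\bar\Phi$ is the standard normal tail function.

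\subsection{Two-Sided Bounds}

\begin{theorem}\label{T.sym}
Let $K\subset\R^n$ be nonempty, closed, convex and symmetric about $0$. For every $\Lambda>1$,
\[
A(K)\le\Psi(K)\qquad\text{and}\qquad\Psi(\Lambda K)\le\frac{\Lambda}{\Lambda-1}\,A(K).
\]
Consequently, for every centered Gaussian process and every $s>0$,
\[
\mathcal A(s)\le\psi(s)\le\frac{\Lambda}{\Lambda-1}\,\mathcal A(s/\Lambda).
\]
\end{theorem}

The choice $\Lambda=2$ gives (\ref{eq.intro}). Both ends of the range of $\Lambda$ are informative. As $\Lambda\downarrow1$ the loss in the radius vanishes, and as $\Lambda\to\infty$ the loss in the value vanishes. The second limit gives exact asymptotics.

\begin{corollary}\label{C.slow}
If either $\psi$ or $\mathcal A$ is finite and slowly varying at $0$, then $\psi(s)/\mathcal A(s)\to1$ as $s\to0$. If either one satisfies $f(s)\le Cf(2s)<\infty$ for all small $s$, then $\psi\asymp\mathcal A$ near $0$.
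\end{corollary}

\subsection{Sharpness}

Take $K=[-\lambda,\lambda]$, so that $A(K)=\int_\lambda^\infty2\bar\Phi(u)\,du/u$. As $\lambda\to0$, both $A(K)$ and $\Psi(K)$ are asymptotic to $\log(1/\lambda)$. So the constant in the first inequality of Theorem \ref{T.sym} is optimal.

For the second inequality, note that $A(K)\le2\bar\Phi(\lambda)/\lambda^2$ and $\Psi(\Lambda K)\ge2\bar\Phi(\Lambda\lambda)$. With $\Lambda=1+\delta$ and $\lambda=\delta^{-1/2}$, this gives
\[
\frac{\Psi(\Lambda K)}{A(K)}\ge\frac{1+o(1)}{e\,\delta}\qquad(\delta\to0).
\]
Thus some dilation is necessary, and the factor $\Lambda/(\Lambda-1)$ is optimal up to a factor $e$ as $\Lambda\downarrow1$.

\section{A Geometric Characterization}\label{S.geom}

Let $V$ be the absolutely convex hull of $\{X_i\}$ in $L^2(\PP)$. The modulus of continuity of the process on $V$ and its inverse are
\[
W(\rho)=\E\sup\{Y:\ Y\in V,\ \E Y^2\le\rho^2\},\qquad
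\rho(t)=\sup\{\rho\ge0:\ W(\rho)\le t\}\in[0,\infty].
\]
Define
\[
k(t)=\frac{t^2}{\rho(t)^2},\qquad G(s)=\int_s^\infty k(t)\,\frac{dt}{t}.
\]
The number $k(t)$ acts as the dimension of the process at resolution $t$. Similar local widths appear in the low-$M^*$ estimate \citep{PT86} and in least squares under convex constraints \citep{Cha14}.

\begin{theorem}\label{T.geom}
For every centered Gaussian process on a countable set and every $s>0$,
\[
\frac14\,G(2s)\ \le\ \psi(s)\ \le\ 42\,G(s/4)+3\log2 .
\]
\end{theorem}

We note two consequences. First, the majorizing measure theorem determines each $W(\rho)$ up to universal constants from the metric space $V$. So Theorem \ref{T.geom} is a purely geometric description of $\psi$.

Secondly, $\psi$ is a bi-Lipschitz invariant of $V$. Suppose that a bijection between the hulls of $X$ and $X'$ fixes $0$, and that both it and its inverse are $L$-Lipschitz. The Sudakov--Fernique inequality gives $W_X(\rho)\le LW_{X'}(L\rho)$, and hence $G_X(s)\le L^4G_{X'}(s/L)$. The same holds with $X$ and $X'$ exchanged. The bijection need not be linear.

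In the polynomial range the characterization takes a simple form.

\begin{corollary}\label{C.poly}
Let $\kappa>0$. Then $\psi(s)\asymp s^{-\kappa}$ as $s\to0$ if and only if $W(\rho)\asymp\rho^{2/(2+\kappa)}$ as $\rho\to0$.
\end{corollary}

\section{Application to Persistence}\label{S.pers}

A set without symmetry has no preferred center, so we optimize over one. Put
\[
J(K)=\inf_{a\in\R^n}\Big\{\frac{|a|^2}{2}+A(K-a)\Big\}.
\]
This is a convex problem, because $D_{K-a}(t)=\E\,d(Z+ta,tK)^2$ is convex in $a$.

\begin{theorem}\label{T.gen}
For every nonempty closed convex $K\subset\R^n$ and every $\Lambda>1$,
\[
J(K)\le\Psi(K)\qquad\text{and}\qquad
\Psi(\Lambda K)\le\max\Big\{2\Lambda^2,\frac{\Lambda}{\Lambda-1}\Big\}J(K).
\]
In particular, every closed convex cone $K$ satisfies $J(K)\le\Psi(K)\le4J(K)$.
\end{theorem}

The event $\{X_i\ge0\text{ for all }i\}$ is a cone, so no dilation is lost for persistence. The first term of $J$ is the cost of lifting the process by a deterministic function. The second is the cost of keeping its fluctuations above the barrier. For stationary data the lift can be taken constant, and one scalar parameter remains.

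\begin{corollary}\label{C.stat}
Let $X\sim N(0,\Sigma)$ in $\R^n$ be invariant in law under a transitive group of coordinate permutations. Assume that $v=\operatorname{Var}(n^{-1}\sum_iX_i)>0$. Let $N_+(t)=N_L(t)$ for the polyhedron $L=\{z:\ (\Sigma^{1/2}z)_i\ge-1\text{ for all }i\}$, and put
\[
J=\inf_{\ell>0}\Big\{\frac{\ell^2}{2v}+\int_\ell^\infty N_+(t)\,\frac{dt}{t}\Big\}.
\]
Then $J\le-\log\PP(X_i\ge0\text{ for all }i)\le4J$.
\end{corollary}

Here $N_+(t)$ is the expected rank of the contact set when $X$ is pushed above the level $-t$ at least Cameron--Martin cost. The corollary covers every stationary field on a discrete torus with $v>0$. It needs no sign condition on the correlations and no regularity of the spectrum.

\section{Discussion}\label{S.disc}

We have reduced small ball and persistence probabilities of arbitrary Gaussian processes to expected values of convex programs, with explicit universal constants. These expectations are governed by typical sample paths, although the events themselves may be extremely rare.

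The results have limits. Like the majorizing measure theorem, they are characterizations, and evaluating $W$ or $N_K$ for a given process can still be hard. In particular, we do not determine the small ball rate of the Brownian sheet with three or more parameters. Outside the slowly varying regime we obtain orders of magnitude, not exact small ball constants or persistence exponents. We also do not claim that the constants $42$ and $4$ are optimal.

\appendix
\section*{Appendix A: Proofs}

We prove Lemma \ref{L.df}, then one upper and one lower bound for $\Psi$, and then deduce the theorems.

\subsection*{Proof of Lemma \ref{L.df}}

If $0$ is not an interior point of $K$, then $K\subset\{z:\ip{u}{z}\le0\}$ for some unit vector $u$. Then $D_K(t)\ge\E\ip{u}{Z}_+^2=1/2$ for all $t$, and $A(K)=\infty$.

Now let $0\in K$. The sets $tK$ increase with $t$, so $D_K$ is nonincreasing. We have $d(z,tK)^2=t^2d(z/t,K)^2$, and $d(\cdot,K)^2$ is $C^1$ with gradient $2(z-\Pi_Kz)$. Therefore
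\[
t\,\partial_t\,d(z,tK)^2=2d(z,tK)^2-2\ip{z}{z-\Pi_{tK}z}.
\]
Since $|z-\Pi_{tK}z|\le|z|$, we may differentiate under the expectation. Gaussian integration by parts gives
\begin{equation}\label{eq.stein}
\E\ip{Z}{Z-\Pi_{tK}Z}=N_K(t).
\end{equation}
Hence $N_K=D_K-tD_K'/2\ge D_K$, and
\[
\int_1^RN_K(t)\frac{dt}{t}=\int_1^RD_K(t)\frac{dt}{t}+\frac{D_K(1)-D_K(R)}2 .
\]
Let $R\to\infty$. If the integral of $D_K(t)/t$ converges, then $D_K(R)\to0$. Otherwise both expressions for $A(K)$ are infinite. \qed

\subsection*{An Upper Bound for $\Psi$}

\begin{proposition}\label{P.up}
Let $K$ be nonempty, closed and convex, let $\Lambda>1$, and put $\beta=\Lambda/(\Lambda-1)$. For every $b\in\R^n$,
\begin{equation}\label{eq.up1}
\Psi(\Lambda K+b)\le\beta A(K)+|b|^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq.up2}
\Psi(\Lambda K)\le\frac{\beta(\beta+1)}2\int_1^\infty D_K(t)\,\frac{dt}{t}.
\end{equation}
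\end{proposition}

\begin{proof}
We may assume $A(K)<\infty$, so that $0$ is an interior point of $K$. Write $\Pi_t=\Pi_{tK}$, $D=D_K$ and $N=N_K$. Let $\mu(dt)=\beta t^{-\beta-1}dt$ on $[1,\infty)$. This is a probability measure with mean $\beta/(\beta-1)=\Lambda$. Define
\[
T(z)=\int_1^\infty\Pi_t(z)\,\mu(dt).
\]

\emph{Step 1: the map.} Each $\Pi_t(z)/t$ lies in $K$, and $t\mu(dt)/\Lambda$ is a probability measure. By convexity, $T(z)\in\Lambda K$. The map $T$ is 1-Lipschitz. It is also injective. Indeed, every $\Pi_t$ is monotone, and for $z\ne z'$ both points are fixed by $\Pi_t$ once $t$ is large. Hence $\ip{T(z)-T(z')}{z-z'}>0$.

By Rademacher's and Fubini's theorems, for almost every $z$ the matrix $\Theta_t=\nabla\Pi_t(z)$ exists for almost every $t$. For such $z$, dominated convergence gives $\nabla T(z)=\int\Theta_t\,\mu(dt)$. We have $0\preceq\Theta_t\preceq I$, and $\Theta_t=I$ for all $t$ beyond some $t_0(z)$.

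\emph{Step 2: the determinant.} Fix such a $z$ and put
\[
M(t)=t^\beta\int_t^\infty\Theta_u\,\mu(du),\qquad t\ge1.
\]
Then $0\prec M(t)\preceq I$, $M(1)=\nabla T(z)$, and $M(t)=I$ for $t>t_0(z)$. The function $M$ is locally absolutely continuous, with $tM'(t)=\beta(M(t)-\Theta_t)$ almost everywhere. Since $M^{-1}\succeq I$ and $\Theta_t\succeq0$, we have $\tr(M^{-1}\Theta_t)\ge\tr\Theta_t$. Thus
\[
\frac{d}{dt}\log\det M(t)=\frac\beta t\tr\big(I-M(t)^{-1}\Theta_t\big)\le\frac\beta t\tr(I-\Theta_t).
\]
Integrate over $[1,\infty)$, take expectations, and apply Lemma \ref{L.df}:
\begin{equation}\label{eq.det}
0\le\E\big[-\log\det\nabla T(Z)\big]\le\beta\int_1^\infty N(t)\frac{dt}{t}=\beta A(K).
\end{equation}

\emph{Step 3: change of variables.} The area formula for the injective Lipschitz map $T+b$ gives
\[
\gamma(\Lambda K+b)\ge\E\Big[\det\nabla T(Z)\,\exp\Big(\frac{|Z|^2-|T(Z)+b|^2}{2}\Big)\Big].
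\]
By Jensen's inequality and (\ref{eq.det}),
\begin{equation}\label{eq.jensen}
\Psi(\Lambda K+b)\le\beta A(K)+\frac12\big(\E|T(Z)+b|^2-n\big).
\end{equation}

\emph{Step 4: the second moment.} By (\ref{eq.stein}), $\E|\Pi_tZ|^2=n-2N(t)+D(t)$. Convexity of the squared norm gives
\begin{equation}\label{eq.second}
\E|T(Z)|^2-n\le\int(D-2N)\,d\mu .
\end{equation}
Let $\tau=\E T(Z)=\int\E(\Pi_tZ-Z)\,\mu(dt)$, so that $|\tau|^2\le\int D\,d\mu$. Since $N\ge D$, the right side of (\ref{eq.second}) is at most $-|\tau|^2$. Hence
\[
\E|T(Z)+b|^2-n\le-|\tau|^2+2\ip{b}{\tau}+|b|^2\le2|b|^2 .
\]
With (\ref{eq.jensen}), this proves (\ref{eq.up1}).

For (\ref{eq.up2}), use $D-2N=-D+tD'$ and integrate by parts:
\[
\int(D-2N)\,d\mu=-\beta D(1)+(\beta-1)\int D\,d\mu
\le-\beta D(1)+\beta(\beta-1)\int_1^\infty D(t)\frac{dt}{t}.
\]
Insert this bound into (\ref{eq.second}) and then into (\ref{eq.jensen}) with $b=0$. By (\ref{eq.A}), the terms in $D(1)$ cancel, and (\ref{eq.up2}) follows.
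\end{proof}

\subsection*{A Lower Bound for $\Psi$}

We use the following facts from optimal transport. Let $\nu$ be a probability measure with density proportional to $e^{-|x|^2/2-U(x)}$, where $U:\R^n\to(-\infty,\infty]$ is convex. There is a map $S$, the gradient of a convex function, that pushes $\gamma$ to $\nu$ \citep{Bre91}. It is 1-Lipschitz \citep{Caf00}. It satisfies the change of variables equation almost everywhere \citep{McC97}.

The martingale generated by $S$ below is the Bass martingale \citep{BBHK20}. The device of reducing a volatility by coupling two Brownian motions through a contraction is taken from \citet{Cou26}. We apply it to a single martingale, once for each dilation.

\begin{proposition}\label{P.low}
Let $K$ be closed and convex with $\gamma(K)>0$. Let $m=\E(Z\mid Z\in K)$ and $L=K-m$. Then
\[
\Psi(K)\ \ge\ \frac{|m|^2}2+D_L(1)+\int_1^\infty D_L(t)\,\frac{dt}{t}\ \ge\ \frac{|m|^2}2+A(L).
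\]
\end{proposition}

\begin{proof}
Let $\nu$ be the conditional law of $Z-m$ given $Z\in K$. It is centered, it is supported in $L$, and it has the form above. Let $S$ be its transport map. Almost everywhere, $0\prec\nabla S\preceq I$, and the change of variables equation reads
\begin{equation}\label{eq.MA}
\Psi(K)=-\log\det\nabla S(z)+\frac{|S(z)+m|^2-|z|^2}2 .
\end{equation}

\emph{Step 1: a bound through the volatility.} Let $B$ be a standard Brownian motion in $\R^n$, and put $\Gamma_r=\E[\nabla S(B_1)\mid B_r]$ for $0\le r<1$. These matrices are symmetric, with $0\prec\Gamma_r\preceq I$. Since $\E S(B_1)=0$, the Clark--Ocone formula and the It\^o isometry give
\[
S(B_1)=\int_0^1\Gamma_r\,dB_r,\qquad \E|S(B_1)|^2=\int_0^1\E\tr\Gamma_r^2\,dr .
\]
The function $-\log\det$ is convex, so $\E[-\log\det\nabla S(B_1)]\ge\E[-\log\det\Gamma_r]$ for each $r$. Taking expectations in (\ref{eq.MA}) therefore gives
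\begin{equation}\label{eq.F}
\Psi(K)\ge\frac{|m|^2}2+\int_0^1\E\tr F(\Gamma_r)\,dr,
\qquad F(\theta)=-\log\theta-\frac{1-\theta^2}2 .
\end{equation}

\emph{Step 2: clipping.} We claim that for every $t\ge1$,
\begin{equation}\label{eq.clip}
D_L(t)\le\int_0^1\E\tr\big[(I-t\Gamma_r)_+^2\big]\,dr .
\end{equation}
Define $C_r=\min\{I,(t\Gamma_r)^{-1}\}$ by functional calculus, so that $I-tC_r\Gamma_r=(I-t\Gamma_r)_+$. Let $\tilde B$ be a Brownian motion independent of $B$, and put
\[
B'_r=\int_0^rC_u\,dB_u+\int_0^r(I-C_u^2)^{1/2}\,d\tilde B_u .
\]
By L\'evy's theorem, $B'$ is a standard Brownian motion in the joint filtration. Its covariation with $B$ is $C_r\,dr$.

Let $y=B'_1-\Pi_{tL}(B'_1)$, so that $\E|y|^2=D_L(t)$. By martingale representation,
\[
y=\E y+\int_0^1H_r\,dB'_r,\qquad \int_0^1\E\tr(H_rH_r^{\top})\,dr\le D_L(t).
\]
The point $tS(B_1)$ lies in $tL$. The variational inequality for projections therefore gives $\ip{y}{tS(B_1)-\Pi_{tL}(B'_1)}\le0$, that is,
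\[
|y|^2\le\ip{y}{B'_1-tS(B_1)} .
\]
The vector $B'_1-tS(B_1)$ is centered. By the It\^o isometry and the Cauchy--Schwarz inequality,
\[
D_L(t)\le\int_0^1\E\tr\big[H_r(I-tC_r\Gamma_r)\big]dr
\le D_L(t)^{1/2}\Big(\int_0^1\E\tr\big[(I-t\Gamma_r)_+^2\big]dr\Big)^{1/2}.
\]
Since $D_L(t)$ is finite, this proves (\ref{eq.clip}).

\emph{Step 3: integration over the dilations.} For $0<\theta\le1$,
\[
(1-\theta)^2+\int_1^\infty(1-t\theta)_+^2\,\frac{dt}{t}
=(1-\theta)^2-\log\theta-2(1-\theta)+\frac{1-\theta^2}2=F(\theta).
\]
Apply this identity to the eigenvalues of $\Gamma_r$ in (\ref{eq.F}). Tonelli's theorem and (\ref{eq.clip}) complete the proof.
\end{proof}

\subsection*{Proof of Theorem \ref{T.sym} and Corollary \ref{C.slow}}

If $\gamma(K)=0$, the first inequality is trivial. Otherwise $m=0$ by symmetry, and it follows from Proposition \ref{P.low}. The second inequality is (\ref{eq.up1}) with $b=0$. Apply both to dilations of the set (\ref{eq.K}), and take increasing limits, to obtain the statement for processes.

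For the corollary, the theorem gives
\[
1\le\frac{\psi(s)}{\mathcal A(s)}\le\frac{\Lambda}{\Lambda-1}
\min\Big\{\frac{\mathcal A(s/\Lambda)}{\mathcal A(s)},\frac{\psi(s)}{\psi(\Lambda s)}\Big\}.
\]
Under slow variation, let $s\to0$ and then $\Lambda\to\infty$. Under the doubling condition, take $\Lambda=2$. \qed

\subsection*{Proof of Theorem \ref{T.geom}}

First let the process be finite and nonzero, with $X_i=\ip{v_i}{Z}$. Identify $V$ with the absolutely convex hull of the $v_i$, and let $K$ be the set (\ref{eq.K}). The support function $h$ of $K$ is the gauge of $V$, and
\begin{equation}\label{eq.dual}
d(z,tK)=\sup_{|y|\le1}\{\ip{z}{y}-t\,h(y)\}.
\end{equation}
Write $D=D_K$, $\sigma=\max_i|v_i|$ and $\mathsf M=\E\max_i|X_i|$. Put
\[
S_\rho=\sup\{\ip{Z}{y}:\ y\in V,\ |y|\le\rho\},
\]
so that $W(\rho)=\E S_\rho$.

The function $W$ is concave, continuous and nondecreasing. It vanishes at $0$ and equals $\mathsf M$ on $[\sigma,\infty)$. For $0<t<\mathsf M$ we thus have $0<\rho(t)<\sigma$ and $W(\rho(t))=t$. For $t\ge\mathsf M$ we have $k(t)=0$. If $\rho\le\sigma$, then $V$ contains two opposite vectors of length $\rho$, so $W(\rho)\ge\rho\sqrt{2/\pi}$. Hence
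\begin{equation}\label{eq.kmin}
k(t)\ge2/\pi\qquad(0<t<\mathsf M).
\end{equation}

\emph{Lower bound.} In (\ref{eq.dual}), take $y=y'/\rho$ with $y'\in V$ and $|y'|\le\rho$. This gives $d(Z,tK)\ge(S_\rho-t)/\rho$. For $2t<\mathsf M$ choose $\rho=\rho(2t)$. Then $\E\,d(Z,tK)\ge t/\rho(2t)$, and so $D(t)\ge k(2t)/4$. By Theorem \ref{T.sym},
\[
\psi(s)\ge\int_s^\infty D(t)\frac{dt}{t}\ge\frac14G(2s).
\]

\emph{Upper bound.} Fix $t<\mathsf M$ and $u\ge2\sqrt{k(t)}$. Put $\rho=2t/u$, so that $\rho\le\rho(t)$ and $\E S_\rho\le t$. Suppose $|y|\le1$ and $h(y)<\infty$. The vector $y/\max\{h(y),1/\rho\}$ lies in $V$ and has length at most $\rho$. On the event $\{S_\rho\le2t\}$ it follows that
\[
\ip{Z}{y}-2t\,h(y)\le2t\big(\max\{h(y),1/\rho\}-h(y)\big)\le2t/\rho=u .
\]
By (\ref{eq.dual}), $d(Z,2tK)\le u$ on this event. The variable $S_\rho$ is a $\rho$-Lipschitz function of $Z$, so Gaussian concentration gives
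\[
\PP\big(d(Z,2tK)>u\big)\le\PP(S_\rho>\E S_\rho+t)\le e^{-t^2/(2\rho^2)}=e^{-u^2/8}.
\]
Integrating this tail and using (\ref{eq.kmin}),
\[
D(2t)\le4k(t)+8e^{-k(t)/2}\le\big(4+4\pi e^{-1/\pi}\big)k(t)\le14\,k(t).
\]
For the remaining range, Theorem \ref{T.sym} and Markov's inequality give
\[
\int_{2\mathsf M}^\infty D(t)\frac{dt}{t}\le\psi(2\mathsf M)\le\log2 .
\]
Now apply (\ref{eq.up2}) to $2sK$ with $\Lambda=\beta=2$:
\[
\psi(4s)\le3\int_{2s}^\infty D(t)\frac{dt}{t}\le42\,G(s)+3\log2 .
\]

\emph{Countable processes.} Let a subscript $n$ refer to the first $n$ coordinates. Then $\psi_n\uparrow\psi$ and $W_n\uparrow W$. The set $\{\rho:W(\rho)\le t\}$ is the intersection of the closed intervals $\{\rho:W_n(\rho)\le t\}$. Hence $\rho_n(t)\downarrow\rho(t)$, and $G_n\uparrow G$ by monotone convergence. Both bounds pass to the limit. \qed

\subsection*{Proof of Corollary \ref{C.poly}}

By Theorem \ref{T.geom}, $\psi(s)\asymp s^{-\kappa}$ is equivalent to $G(s)\asymp s^{-\kappa}$. The function $k$ is nonincreasing. For finite processes this follows from the concavity of $W$, and it persists in the limit. Therefore, for $L>1$,
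\[
\frac{G(s)-G(Ls)}{\log L}\le k(s)\le\frac{G(s/2)}{\log2}.
\]
Taking $L$ to be a large constant shows that $G(s)\asymp s^{-\kappa}$ implies $k(s)\asymp s^{-\kappa}$. The converse follows by integration, since $k$ vanishes beyond $\E\sup_i|X_i|$, which is finite once $W$ is finite at some positive point. Finally, $k(t)\asymp t^{-\kappa}$ means $\rho(t)\asymp t^{1+\kappa/2}$. Since $W$ is monotone, this is equivalent to $W(\rho)\asymp\rho^{2/(2+\kappa)}$. \qed

\subsection*{Proof of Theorem \ref{T.gen}}

The inequality $J(K)\le\Psi(K)$ is trivial if $\gamma(K)=0$. Otherwise it follows from Proposition \ref{P.low} with $a=m$. For any $a$ we have $\Lambda K=\Lambda(K-a)+\Lambda a$, so (\ref{eq.up1}) gives
\begin{equation}\label{eq.shift}
\Psi(\Lambda K)\le\frac{\Lambda}{\Lambda-1}A(K-a)+\Lambda^2|a|^2 .
\end{equation}
Taking the infimum over $a$ proves the second inequality. For a cone, $\Lambda K=K$. The choice $\Lambda=4/3$ gives $\Lambda/(\Lambda-1)=4$ and $2\Lambda^2<4$. \qed

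\subsection*{Proof of Corollary \ref{C.stat}}

The matrix $\Sigma^{1/2}$ commutes with the permutation matrices of the group. By transitivity, $\Sigma\mathbf 1=nv\mathbf 1$. The cone $K=\{z:\Sigma^{1/2}z\ge0\}$ is invariant under the group and contains $\mathbf 1$ in its interior. Also $\gamma(K)=\PP(X_i\ge0\text{ for all }i)>0$.

For $\ell>0$ let $a_\ell=\ell\,\mathbf 1/\sqrt{nv}$. Then $|a_\ell|^2=\ell^2/v$ and $K-a_\ell=\ell L$. By Lemma \ref{L.df},
\[
\frac{|a_\ell|^2}{2}+A(K-a_\ell)=\frac{\ell^2}{2v}+\int_\ell^\infty N_+(t)\frac{dt}{t}.
\]
The barycenter $m=\E(Z\mid Z\in K)$ is invariant under the group and is an interior point of $K$. So it equals $a_\ell$ for some $\ell>0$. Proposition \ref{P.low} now gives the lower bound, and (\ref{eq.shift}) with $\Lambda=4/3$ gives the upper bound. \qed

\end{document}
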